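\documentclass[11pt]{amsart}
\usepackage{palatino,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{\mathcal{F}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\inte}{int}

\title{Foliated Open Books, Flows, and Braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a direct proof of the Giroux Correspondence for the foliated open books of Licata and V\'ertesi: two foliated open books with the same boundary foliation support the same contact structure if and only if they have a common positive stabilization. The original proof is a reduction to partial open books. Ours assumes no version of the correspondence, and it includes the classical case of closed three-manifolds. We treat an open book as a complex-valued function, and in place of cell decompositions and bypasses we use braids and a convex cone of cohomology classes attached to a Reeb flow.
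\end{abstract}

\maketitle

\section{Introduction}

An open book can be recorded by a single complex-valued function: the binding is its zero set and the pages are the level sets of its argument. Functions can be multiplied, and the aim of this paper is to show that this operation leads to a short proof of the Giroux Correspondence, with or without boundary.

Thurston and Winkelnkemper \cite{TW} built a contact structure from an open book, and Giroux \cite{Gi02} discovered that the structure determines the open book up to positive stabilization. Honda, Kazez, and Mati\'c \cite{HKM} extended this to partial open books, and Licata and V\'ertesi \cite{LV} to foliated open books, which record a singular foliation on the boundary. The proof in \cite{LV} passes through Morse and abstract models, sorts the critical submanifolds, extracts a partial open book, and then adapts the argument of \cite{HKM}. It depends in turn on the proof for closed manifolds. The recent complete proofs of that case, by Breen, Honda, and Huang \cite{BHH} and by Licata, Scharitzer, and V\'ertesi \cite{LSV}, rest on a classification of the moves relating bypass decompositions.

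The earlier work closest in spirit to ours is that of Giroux and Mohsen (see \cite{Gi02} and \cite[Section 1.1]{BHH}). They use approximately holomorphic functions whose argument has differential close to a large multiple of the contact form, and they compare the open books that arise this way. We construct such functions topologically, by Tischler's method of integral approximation \cite{Ti}, and we show how to reach them from an arbitrary open book.

Several other ingredients are borrowed. Montesinos and Morton \cite{MM} lifted Markov stabilization to Hopf plumbing, and Bode \cite{Bo} studied fibrations given by loops of polynomials. Our stacks are a form of Fried's sum \cite{Fr}, applied to braided surfaces of the kind used by Bennequin and Rudolph \cite{Be,Ru}. Cables of open books were studied in \cite{BEV}, and Alexander's trick in open books in \cite{Pa}. Our cross-sections are close to the flow-spines of \cite{IIKN}.

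Here is the example that guides the proof.

\begin{example}\label{ex:torus}
The function $w^2-v^n$ on $S^3\subset\C^2$ defines an open book whose binding is the closed braid $\sigma_1^n$. Near the circle $w=0$ it is a loop of polynomials in $w$ whose critical value turns $n$ times about the origin. One more turn adds a crossing to the braid and positively stabilizes the open book. We will see that when the argument turns quickly enough, crossings may be added or removed anywhere, each at the cost of one (de)stabilization.
\end{example}

\subsection{Results}

We prove the following theorem, which is \cite[Theorems 1.4 and 6.9]{LV}. The definitions are recalled in Section~\ref{sec:fob}, and $\partial M$ may be empty.

\begin{theorem}[Giroux Correspondence, see Section~\ref{sec:giroux}]\label{thm:main}
Two foliated open books on $M$ with the same boundary foliation support the same contact structure if and only if they become isotopic after finitely many positive stabilizations of each.
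\end{theorem}

To compare two open books, we cut the Reeb flow of a contact form $\lambda$ into finite segments by a family of discs. The segments through the boundaries of the discs form walls on which $\lambda$ is closed. An integral class on the walls near $k[\lambda]$, for $k$ large, determines an open book up to stabilization. The result depends neither on the class nor on the discs, so it is unchanged when $\lambda$ is deformed. Finally, every open book is equivalent to a cable of itself which arises from this construction.

Beyond the construction of supported contact structures and classical facts about surfaces, the proof quotes two results. Giroux's collar for a convex surface is used once, at $\partial M$. Eliashberg's theorem on tight balls is used only for the easy direction. The separate existence and uniqueness theorems of \cite{LV} are not reproved here; see Remark~\ref{rmk:support}.

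\subsection{Organization of the Paper}
Section~\ref{sec:fob} fixes the definitions. Section~\ref{sec:models} identifies the local modifications of a function that are stabilizations, and Section~\ref{sec:cable} uses them to cable a foliated open book without changing its boundary. Section~\ref{sec:flow} builds open books from Reeb flows. We assemble the proof in Section~\ref{sec:giroux}.

\section{Foliated open books}\label{sec:fob}

In this section we recall the objects of \cite{LV} and describe them by functions. Throughout, $M$ is a compact, connected, oriented three-manifold and $S^1=\R/2\pi\Z$. A function \emph{increases} along a curve if its derivative there is positive.

\subsection{Embedded foliated open books}

\begin{definition}
A \emph{foliated open book} $(B,\theta)$ consists of a nonempty, oriented, properly embedded one-manifold $B$ and a submersion $\theta\colon M\setminus B\to S^1$ which is the angular coordinate near $B$. The restriction $\theta|_{\partial M}$ is required to be Morse, with distinct critical values on each component of $\partial M$ and with no circles among its level sets.
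\end{definition}

A point of $\partial B$ is positive if $B$ leaves $M$ there, and a saddle of $\theta|_{\partial M}$ is positive if $\theta$ increases outward there. The \emph{boundary foliation} $\F$ is $\theta|_{\partial M}$ together with these signs. In \cite{LV} it is taken up to reparameterization of $S^1$; we fix a parameterization. The leaves flow from the positive to the negative points of $\partial B$ and form no cycles. We also fix a \emph{dividing curve} $\Gamma$, transverse to the leaves, which splits $\partial M$ into regions $R_\pm$ containing the singular points of each sign.

A \emph{book} is a complex function $f$ which is transverse to zero and whose argument has no critical points. Zero sets are oriented as preimages, and positive real factors are ignored. Every foliated open book has the form $(f^{-1}(0),\arg f)$. A path of books $f_s$ that is constant near $\partial M$ comes from an isotopy. Indeed, we can solve $df_s(V)=-\dot f_s$ near the zero set, solve the corresponding equation for $\arg f_s$ elsewhere, patch the solutions, and integrate $V$.

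A \emph{finger} is a disc that meets $B$ once and is foliated by the pages as a round disc is by its radii.

\begin{lemma}\label{lem:finger}
Let $(B,\theta)$ be a foliated open book.
\begin{enumerate}
\item Every point of $\inte M\setminus B$ is joined to $B$ by an arc in the interior of its page, and so lies on the boundary of a finger.
\item Let $\mu$ be a one-form with $d\mu>0$ on the pages near $B\cup\partial M$. Then $d(\mu+\nu)>0$ on all the pages for some $\nu$ which vanishes near $\partial M$, is closed near $B$, and is nonnegative on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points joined to $B$ form an open set. Following leaves on $\partial M$ always leads to $B$, so the remaining points lie on closed components of pages, and these also form an open set. Connectedness gives the arc, and pushing a meridian disc along it gives the finger.

On a thickened finger with coordinates $(r,\theta,z)$, take the form $p(r)q(z)\,dz$, where $p$ falls from $1$ to $0$ and $q$ is a bump function. Its differential is nonnegative on the pages and positive where $p'q\neq0$. Let $\nu$ be a large multiple of a finite sum of such forms.
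\end{proof}

\subsection{Compatible contact structures}

A one-form $\alpha$ is \emph{adapted} if $d\alpha>0$ on the pages and $\alpha>0$ on $B$. Let $\rho$ be a nondecreasing function of the distance $r$ to $B$, equal to $r^2$ near $B$ and constant outside a thin tube. For large $K$, the form $\alpha+K\rho\,d\theta$ is contact. Its characteristic foliation on $\partial M$ is a small perturbation of $\F$ with the same signs, so it is divided by $\Gamma$. See \cite{TW,Gi02} and \cite[Theorem 2.21]{IK}.

We call two contact structures \emph{isotopic} if they are joined by a path of contact structures whose boundary foliations are divided by $\Gamma$. Adapted forms make up a convex set, so the construction above gives a single isotopy class. The open book \emph{supports} the structures in this class.

\begin{remark}\label{rmk:support}
In \cite{LV}, support is phrased as the existence of an adapted contact form whose boundary foliation is strongly topologically conjugate to $\F$, and \cite[Theorem 7.2]{LV} states that this singles out one isotopy class. The forms above satisfy that condition, so they represent that class. We take them as the definition. The cited theorem serves only to match the two wordings.
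\end{remark}

\subsection{Stabilization}

Let $\gamma\subset\inte M$ be an arc in a page with endpoints on $B$. Let $N(\gamma)$ be a ball around it that meets nearby pages in a rectangle and the other pages in two half discs. \emph{Stabilization} along $\gamma$ replaces $N(\gamma)$ by $S^3\setminus N(\gamma_0)$, where $\gamma_0$ is an essential arc in an annular page of the positive Hopf book $wv$. All our stabilizations are positive. We call books \emph{equivalent}, and write $f\sim f'$, if they are related by stabilizations, destabilizations, and isotopies in $\inte M$.

The closed case of the next observation appears in \cite{LV2}.

\begin{lemma}\label{lem:common}
Equivalent books have a common stabilization.
\end{lemma}

\begin{proof}
Two stabilizing arcs can be moved to different pages and given different endpoints. The stabilizations then have disjoint supports and commute. Hence a destabilization followed by a stabilization can be replaced by a stabilization followed by a destabilization. Repeat until all the stabilizations come first.
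\end{proof}

\section{Local Models}\label{sec:models}

In this section we give two formulas for stabilization. We use them to show that a book remains in its equivalence class when we change a braid in its binding, or add copies of a surface to its pages, under suitable hypotheses.

\subsection{Two models for stabilization}

\begin{lemma}[Meridian]\label{lem:meridian}
Suppose that a book $f$ equals $w$ in an oriented chart $(w,z)\in\C\times\R$. Let $h$ be a function of $(|w|^2,z)$ which equals $1$ outside a ball in the chart and vanishes transversely on one circle. If $\arg h$ gains $2\pi$ along $B$, then $fh$ is a stabilization of $f$.
\end{lemma}

\begin{proof}
The product is a book because $\partial_\theta\arg(fh)=1$, and any two choices of $h$ are homotopic through such functions. Removing a rotation-invariant ball centered on $\{w=0\}$ from the Hopf book $wv$ leaves a book of this form. Thus $fh$ is the connected sum of $f$ and the Hopf book along their bindings. This is stabilization along a boundary-parallel arc.
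\end{proof}

For small $\delta>0$, fix a function $H\colon\C\to\C$ with the following properties:
\begin{itemize}
\item[-] $H(\zeta)=\zeta$ near $0$, and $H$ has no other zero;
\item[-] $H=1$ outside the half strip $\{\Re\zeta<\delta,\ |\Im\zeta|<\delta\}$;
\item[-] $H$ depends only on $\Im\zeta$ where $\Re\zeta\le-\delta$;
\item[-] $H>0$ on the positive real axis, and $\arg H$ is nondecreasing on each circle about $0$.
\end{itemize}
One obtains $H$ by concentrating the variation of $\arg\zeta$ near the negative real axis.

\begin{lemma}[Crossing]\label{lem:crossing}
Let $f_c$, $|c|\le2\delta$, be a family of functions that is constant near $\partial M$. Suppose that
\[f_c=e^{i\psi(t)}H(w^2-c-it),\qquad \psi'>0,\]
in an oriented chart $\{|w|^2\le10\delta,\ |t|\le10\delta\}$, and that each $f_c$ is a book outside the chart. Then $f_{2\delta}$ is isotopic to a stabilization of $f_{-2\delta}$.
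\end{lemma}

\begin{proof}
In the chart, $f_c$ is the pullback of the book $e^{i\psi(t)}H(\zeta)$ by a double cover branched over the graph of $\eta(t)=-c-it$. We can change the middle of the path $\eta$ by composing the cover with a level-preserving diffeomorphism, which is unique up to isotopy \cite{Sm}. The pullback is a book whenever $\eta$ avoids $0$ and $\arg H(\eta)$ is nondecreasing. So we obtain an isotopy by letting $c$ increase while holding the middle of $\eta$ on the line $\Re\zeta=2\delta$.

The path $-2\delta-it$ is homotopic, through such paths, to the held path with a fast lasso inserted at $t=0$. The lasso runs in along the positive real axis, once counterclockwise around $0$, and back. It lies in a thin ball $A$ around the segment $[0,2\delta]\times\{0\}$. This segment lies in a page and lifts to an arc $\gamma$, and $A$ lifts to $N(\gamma)$.

As in \cite{MM}, inserting the lasso is a Hopf plumbing along $\gamma$. To check this, cap off $A$ to get the disc book of $S^3$, closing the original branch arc to a meridian. With the lasso, the branch curve is an unknotted closed two-braid, so it is the closure of $\sigma_1^{\pm1}$. Its double cover is a Hopf book in which the cap lifts to $N(\gamma_0)$.

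The sign of the plumbing is unchanged if we deform to the case where $H(\zeta)=\zeta$ and the held path is constant. There the lasso moves the two zeros $w=\pm\sqrt{-\eta}$ through a counterclockwise half turn. In Example~\ref{ex:torus} this turns the unknot into the positive Hopf link, so the plumbing is positive.
\end{proof}

\subsection{Braided functions}

Let $Q$ be a compact oriented surface without closed components. A function $Q\to\C$ \emph{has positive zeros} if it does not vanish on $\partial Q$ and is an orientation-preserving local diffeomorphism at each zero. The number of zeros is then its degree on $\partial Q$.

A \emph{box} is an oriented product $Q\times[0,1]\subset\inte M$, with last coordinate $z$. Its \emph{levels} are the surfaces $Q\times\{z\}$, and its \emph{rims} are their boundaries. A function on a box is \emph{braided} if it has positive zeros on each level. A \emph{half twist} is a family $g_c$, $|c|\le 2\delta$, which equals $H(w^2-c-it)$ in one level-preserving chart and is braided elsewhere.

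\begin{lemma}\label{lem:braid}
Suppose that $Q$ is connected and that the degree on $\partial Q$ is $n\geq1$.
\begin{enumerate}
\item A nonvanishing function near $\partial Q$ has an extension with positive zeros, which is unique up to homotopy through such extensions.
\item If $n\ge2$ or $Q$ is a disc, then two braided functions that agree near the boundary of a box are related by half twists and braided homotopies supported in its interior.
\end{enumerate}
\end{lemma}

\begin{proof}
Extensions exist because the degree is the only obstruction. The space of extensions fibers over the space of configurations of $n$ points in $\inte Q$. After normalizing near the zeros, two functions in a fiber have a nonvanishing quotient. The components of the fiber are therefore contractible and indexed by $H^1(Q,\partial Q)=H_1(Q)$, and a braid acts on them by adding its homology class. This action is transitive, which proves (1).

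It also follows that the fundamental group of the space of extensions is the group of null-homologous braids. Killing the half twists in the braid group gives $\pi_1(\operatorname{Sym}^nQ)$, which is $H_1(Q)$ under the hypotheses of (2). So every null-homologous braid is a product of half twists. Each of these is realized by bringing two zeros together and passing through the model family.
\end{proof}

A braided function $g$ \emph{climbs} if $\partial_z\arg g>0$ at every critical point of $\arg g$ on a level. A climbing function is a book on the box. For any braided $g$, these critical points form a compact set disjoint from the zeros. Hence $e^{i\psi(z)}g$ climbs wherever $\psi'$ is large, and the bound is uniform in compact families. Lemmas~\ref{lem:crossing} and \ref{lem:braid} now give the following.

\begin{corollary}\label{cor:room}
Let $g_0$ and $g_1$ be as in Lemma~\ref{lem:braid}(2). There are a compact set $C$ in the interior of the box and a number $m_0$ with this property: if a book equals $e^{i\psi(z)}g_0$ near $C$, with $\psi'\ge m_0$ there, then replacing $g_0$ by $g_1$ gives an equivalent book. \qed
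\end{corollary}

\subsection{Stacks}

Suppose that $\arg g$ increases along the rims of a box. Choose a collar of $\partial Q$, with outward coordinate $s$, so thin that $\arg g$ increases along all the circles on which $s$ and $z$ are constant. Let $\psi$ rise from $0$ to $2\pi$, with $\psi'>0$ on $(0,1)$ and $\psi$ flat at the ends.

\begin{definition}
A \emph{stack of $m$ sheets} is a function $h_m$ which equals $1$ outside the box, equals $e^{im\psi(z)}$ over the complement of the collar, and over each component of the collar is a function of $s-iz$ with positive zeros.
\end{definition}

The zero set of $h_m$ consists of $m$ parallel copies of $\partial Q$. Over the collar, $gh_m$ is a book because $h_m$ is constant on the circles just mentioned. Over the rest of $Q$, it climbs for every $m$ if $g$ climbs. If $g$ is braided and climbs near the top and bottom, then $gh_m$ climbs there for large $m$. In either case Lemma~\ref{lem:braid}(1) shows that the choices affect $gh_m$ only by isotopy.

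Given a function with positive zeros on a surface, orient the level curves of its argument so that the zeros are sources. We call the function \emph{simple} if the other singularities are nondegenerate saddles and the leaves form no cycles. On a disc the second condition follows from the first: a cycle has degree zero, so it would enclose no zeros, and hence an extremum.

We will sometimes \emph{insert a zero}, by slitting along the forward half of a leaf and filling the slit with a thin band of leaves from a new source. This creates one source and one saddle, as in the model $y+\arg(x+iy)$.

\begin{lemma}[Stacking]\label{lem:stack}
Suppose that a book $f$ climbs a box, that $\arg f$ increases along the rims, and that $f$ is simple on some level. Then $fh_m\sim f$ for every $m$.
\end{lemma}

\begin{proof}
Since $f$ climbs, we may concentrate the growth of $m\psi$ in $m$ short intervals near the simple level, and split $h_m$ into single sheets with disjoint supports. Nearby levels are also simple, so it suffices to add one thin sheet. Choose the product structure near the level so that $\arg f=u+z$, where $u$ is the argument on the level $z=0$. After a perturbation, no leaf of $u$ joins two saddles.

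Now $Q$ consists of discs about the zeros, bands along the stable separatrices, and a collar. So there is a Morse function $\ell$ on $Q$ that increases along the leaves, is constant on $\partial Q$, and has distinct saddle values. We may arrange that in local coordinates $\ell=|w|^2$ and $u=\arg w$ at each zero, and $\ell+iu=w^2+\text{const}$ at each saddle.

For small $\delta$, consider the family
\[f\cdot H(\ell-c-iz).\]
It equals $f$ for $c<-\delta$, and it has the form $fh_1$ for $c$ just below $\max\ell$. It is a family of books, except over critical points of $\ell$ with $|\ell-c|\le\delta$. Passing a minimum is the stabilization of Lemma~\ref{lem:meridian}. At a saddle, normalize so that $\ell+iu=w^2$ and put $t=u+z$. Then $\arg f=t$ and $\ell-c-iz=w^2-c-it$, so passing the saddle is the stabilization of Lemma~\ref{lem:crossing}.
\end{proof}

\begin{remark}\label{rmk:widen}
Starting the same family at a later value of $c$ widens an existing stack from $Q$ to a larger surface $Q'$. For this, the hypotheses are needed only over a neighborhood of the closure of $Q'\setminus Q$.
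\end{remark}

\section{Cabling foliated open books}\label{sec:cable}

In this section we replace $\theta$ by a large multiple of itself in the interior of $M$. This makes room to add any closed braid to the binding.

Let $f$ define a foliated open book. A function $g$, transverse to zero and nonvanishing on $B$, is \emph{admissible} if $\arg g$ increases along $B$ and $\theta$ increases along $g^{-1}(0)$. A \emph{pattern} of degree $k$ and radius $\varepsilon$ is a simple function $P\colon\C\to\C$ with $d\arg P=k\,d\arg\zeta$ for $|\zeta|\ge\varepsilon$.

For small $\varepsilon$ and large $k$, the \emph{cable} $P(f)g$ is a book. Its argument increases along the curves $f=\text{const}$ in a fixed tube about $B$. Outside that tube it is a multiple of $e^{ik\theta}g$, which climbs when the pages are used as levels.

\begin{lemma}\label{lem:cables}
If $g$ and $g'$ are admissible and agree near $\partial M$, then $P(f)g\sim P(f)g'$ for all patterns of sufficiently small radius and sufficiently large degree.
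\end{lemma}

\begin{proof}
We make finitely many changes to $g$ and $g'$, chosen independently of $P$. A homotopy through admissible functions gives an isotopy of cables. We may also add a meridian to $g$: make $g$ constant on each meridian disc along a short arc of $B$, and multiply it by a sheet on this box. On each level the cable is a constant multiple of $P$, so Lemma~\ref{lem:stack} applies.

Add meridians until $\arg g$ and $\arg g'$ gain the same amount along each component of $B$. After a homotopy, $g=g'$ near $B$. Then add two more meridians on each component, the same for both functions. Now $g=g'$ outside a compact set $C\subset\inte M\setminus B$. By Lemma~\ref{lem:finger}(1) and compactness, we may enlarge $C$ so that each of its points is joined to two zeros of $g$ within $C$ and within a page. In each page, $C$ then has arbitrarily small compact neighborhoods with no zeros on the boundary and at least two zeros in every component.

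Cut $S^1$ into short intervals so that, over each one, $C$ lies in a box whose levels are such neighborhoods. Both functions are braided on these boxes. At each cutting page, apply Lemma~\ref{lem:braid}(1) to a neighborhood of $C$ contained in both adjacent boxes. This gives a braided homotopy after which $g=g'$ near that page. The functions now agree near the boundary of every box, and Corollary~\ref{cor:room} applies with $\psi=k\theta$.
\end{proof}

\begin{proposition}[Cabling]\label{prop:cable}
Let $N\subset\inte M$ be the complement of a collar. Suppose that $f_0$ and $f_1$ define foliated open books that agree near the closure of $M\setminus N$ and have no circle leaves on $\partial N$. Let $g_i$ be admissible for $f_i$ on $N$, with $g_0=g_1$ near $\partial N$. Then for every $\varepsilon>0$ there are patterns $P$ of radius $\varepsilon$ and arbitrarily large degree, and books $f_i'\sim f_i$, such that
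\[f_i'=P(f_i)g_i\ \text{ on }N,\qquad f_0'=f_1'\ \text{ outside }N.\]
\end{proposition}

\begin{proof}
Write $f$ for either book. All constants, and all choices near $\partial M$, will be the same for both. We first construct one cable by stacking, and then appeal to Lemma~\ref{lem:cables}.

\smallskip\noindent\emph{Step 1: adding meridians.}
Take $|f|$ to be a nondecreasing function of the distance to $B$, equal to $1$ outside a tube. Replacing $\partial M$ by a nearby parallel surface, assume that all its critical values are distinct. Choose a thin collar with inward coordinate $s$, such that $f$ is independent of $s$ near $B$ and the boundary foliation is independent of $s$ near the saddles. Let $\chi(s)$ vanish near $\partial M$ and then increase to $1$. Put
\[F=\chi f,\qquad U=\{|F|\le1/2\}.\]
The nonzero level curves of $F$ in $U$ are parallel to the boundaries of the pages, and they are singular only at the saddles in the collar.

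Choose $\phi\colon U\to S^1$ which is rotation-invariant in the tube and increases along these curves and along $B\cap\{\chi>0\}$. Where $\chi\le3/4$, take $\phi=\chi\ell$. Here $\ell\colon\partial M\to[-1,1]$ increases along the leaves, and in the tube it is rotation-invariant with sign opposite to that of the point of $\partial B$. Continue $\phi$ along the tube so that $e^{i\phi}=-1$ at least twice on each component of $B$. On $U$, set $G=(1-|F|^2)e^{i\phi}$.

Choose at least two pages that miss the saddles in the collar, including one between any two consecutive critical values. By Hurwitz's classical construction, an orientation-preserving covering $\partial S\to S^1$ of degree at least two, with $S$ a compact connected oriented surface, extends to a simple branched covering of the disc. So $G$ extends over the rest of each chosen page as a simple branched covering of $\{|\zeta|\le3/4\}$. Extend it over the rest of $M$ as any map to this disc. For $a$ slightly less than $1$, put
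\[g_*=\frac{G+a}{1+aG}.\]

This function equals $1$ near $\partial M$. As $a\to1$, it converges smoothly to $1$ away from the finitely many points of $B$ where $G=-1$. Near each of these points it is rotation-invariant and vanishes on one meridian. Thus $fg_*$ climbs with respect to the pages. Cutting off $\log g_*$ away from those points and applying Lemma~\ref{lem:meridian} gives $fg_*\sim f$.

The M\"obius map takes each circle $|\zeta|=c$ with $a<c\le1$ to a circle around $0$. So $\arg g_*$ increases along the level curves of $F$ with $|F|^2<1-a$. Also, $g_*$ is simple on the chosen pages, since it is a branched covering there and its modulus increases along the leaves.

\smallskip\noindent\emph{Step 2: adding pages.}
Since $\partial_s\theta\ne0$ at the saddles, two surfaces $\{|F|=r\}$ with different small radii have their saddles on different pages. We can therefore cover $S^1$ by the interiors of intervals $J_j$, each containing the value of a chosen page, so that
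\[\{|F|\ge r_j,\ \theta\in J_j\}\]
is a box whose levels lie in pages. We take the $r_j$ distinct and smaller than $\varepsilon$ and $\sqrt{1-a}$.

Add a stack on each box, in order of increasing $r_j$, taking each stack to be a function of $F$. When we reach a box, the argument of the book there is $\psi(\theta)+\arg g_*$ with $\psi'\ge1$. By Step 1, Lemma~\ref{lem:stack} applies.

To choose the stacks, take a partition of unity $\sigma_j$ on $S^1$, with $\sigma_j>0$ exactly on $\inte J_j$ and with rational mean values $q_j$. Use $(k-1)q_j$ sheets and $\psi_j'=\sigma_j/q_j$, where $k-1$ is any large common denominator. Where $\chi>0$, the resulting book is $P(F)g_*$, and $d\arg P=k\,d\arg\zeta$ for $|\zeta|\ge\varepsilon$. We obtain a simple $P$ by creating the zeros of each stack through insertion.

\smallskip\noindent\emph{Step 3: changing the braid.}
The two books just constructed agree outside $M'=\{\chi\ge1/4\}$. Extend $g_0$ and $g_1$ over $M'\setminus N$ by the same generic function, equal to $g_*$ near $\partial M'$. We make this extension admissible by Alexander's trick. Cut the new zero set into short arcs. By Lemma~\ref{lem:finger}(1), applied to $M'\setminus N$, each arc lies in a thickened finger. It is therefore homotopic to an arc along which $\theta$ increases, going once around $B$ if necessary. After smoothing, these arcs form a curve homologous to the old zero set, so they are the zero set of another extension.

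Add meridians until the argument of this extension has positive total gain along each arc of $B$ in $M'\setminus N$. A homotopy then makes it admissible. Lemma~\ref{lem:cables}, applied to $F$ on $M'$, replaces $g_*$ by the extended $g_i$.
\end{proof}

\section{From contact forms to foliated open books}\label{sec:flow}

In this section we associate books to a Reeb flow, and we show that their equivalence class is constant along a path of contact forms.

Let $N\subset\inte M$ be the complement of a collar. We assume that $\partial N$ has corners and consists of a top, a bottom, and a side $\Gamma\times[0,1]$. Near $\partial N$, fix a vector field that enters through the bottom, leaves through the top, and is tangent to the segments of the side. Its flow defines thin boxes in $N$ along the top and bottom. Fix also a circle-valued function $\theta$ near the side that increases along the flow and along the rims of these boxes.

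We consider contact forms $\lambda$ on $N$ that have the same periods as $d\theta$ on the side, and whose Reeb field $X$ is a positive multiple of the fixed field near $\partial N$ and on these boxes. A \emph{boundary function of degree $k\geq2$} is a book $b$, defined near the closure of $M\setminus N$, which climbs near the top and bottom and satisfies $d\arg b=k\,d\theta$ near the side. If $M$ is closed, then $N=M$ and all these conditions are empty.

\subsection{Cross-sections}

A \emph{cross-section} $D$ is a finite union of disjoint discs in $\inte N$, transverse to $X$ and missing the top and bottom boxes, such that $\lambda>0$ on $\partial D$ and every orbit that stays in $N$ for all time meets $\inte D$. The next lemma shows in particular that cross-sections exist.

\begin{lemma}\label{lem:small}
Let $C\subset\inte N$ be compact, let $\Sigma$ be a finite union of compact surfaces transverse to $X$, and let $\tau>0$. There are finitely many disjoint, arbitrarily small, transverse discs missing $\Sigma$, with $\lambda>0$ on their boundaries, whose interiors meet the forward orbit of every point of $C$ within time $\tau$.
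\end{lemma}

\begin{proof}
It suffices to treat, one after another, finitely many short cylinders $E\times J$ in charts where $\lambda=dz+x\,dy-y\,dx$, adding the earlier discs to $\Sigma$ each time. Cover $E$ by discs of radius $\varepsilon$ centered on a lattice of mesh $\varepsilon$. Lift each to the contact plane at some point above its center; then $\lambda>0$ on its boundary. Each lift has height $O(\varepsilon)$, and in its vertical column it must avoid a bounded number of surfaces of height $O(\varepsilon)$. For small $\varepsilon$ the lifts can therefore be placed one at a time.
\end{proof}

Thicken the discs of $D$ along the flow to disjoint boxes, with $\lambda>0$ on all their rims. Let $N^\circ$ be the closure of the complement of all the boxes, including those at the top and bottom. By compactness, the orbits in $N^\circ$ are segments of bounded length. The segments that meet the side of a box sweep out the \emph{walls} $W$.

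We perturb $D$ so that it is \emph{generic}: no segment runs along the side of a box more than twice, and walls cross transversely. Then $N^\circ\setminus W$ is a finite union of prisms, each the product of a connected surface with an orbit segment. We call these surfaces \emph{sectors}. Apart from the side of $N$, the walls retract onto a graph made of the circles $\partial D$ and disjoint segments connecting them. Its edges in $\partial D$ are \emph{rim edges}.

\begin{definition}
A class in $H^1(W;\R)$ is \emph{positive} if it is positive on the boundary of every sector and is represented by a closed form near $W$ that is positive on $X$ and on the rims.
\end{definition}

The positive classes form an open convex cone, and the contact condition says that this cone is nonempty. Indeed, $d\lambda$ vanishes on each wall, so $\lambda$ agrees on $W$ with a closed form defined near $W$. Its class $[\lambda]$ is positive on the boundary of every sector by Stokes' theorem.

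A class is \emph{integral} if its periods lie in $2\pi\Z$. Each rim edge has a dual integral class $e$, and these generate the integral classes that vanish on the side of $N$. We call an integral class $a$ \emph{deep} if $a+\sum c_ee$ is positive whenever all $|c_e|\le1$. Integral classes within a bounded distance of $k[\lambda]$ are deep for large $k$.

\subsection{Carried functions}

Fix a boundary function $b$.

\begin{definition}
A function $g\colon N^\circ\to\C$ is \emph{carried} by $(\lambda,D)$ if
\begin{itemize}
\item[-] $Xg=\kappa g$ for a smooth function $\kappa$ with $\Im\kappa>0$;
\item[-] $g$ does not vanish on $W$ and has positive zeros, at least one, on each sector;
\item[-] $\arg g$ increases along the rims, and $g=b$ near the side of $N$.
\end{itemize}
Its \emph{class} is $[d\arg g]\in H^1(W;\R)$, and we call $g$ deep if its class is deep.
\end{definition}

Extend a carried function by $b$ outside $N$, and use Lemma~\ref{lem:braid}(1) to \emph{fill} each box with a braided function. Let $h_m$ now denote the product of stacks of $m$ sheets on all the boxes. The filled function climbs near the top and bottom of each box, so $gh_m$ is a book on $M$ for large $m$.

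For functions carried by possibly different pairs, write $g\approx g'$ if the resulting books are equivalent for all large $m$. By Corollary~\ref{cor:room}, this relation does not depend on the fillings.

\begin{lemma}\label{lem:class}
Every positive integral class that agrees with $[d\arg b]$ on the side is the class of a carried function. Carried functions with the same class satisfy $g\approx g'$.
\end{lemma}

\begin{proof}
A positive representative of the class is $d\arg g$ for a nonvanishing function $g$ near $W$, and we may take $g=b$ near the side. Lemma~\ref{lem:braid}(1) extends $g$ over the bottom of each prism. Extend $\kappa=Xg/g$ over the prisms with $\Im\kappa>0$, and solve $Xg=\kappa g$.

If $g'$ has the same class, then $g'=e^vg$ near $W$. Use the homotopy $e^{sv}g$ near $W$, Lemma~\ref{lem:braid}(1) on the bottoms of the prisms, and linear interpolation for $\kappa$. This homotopy of carried functions extends to the fillings, so for large $m$ it gives a path of books.
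\end{proof}

\subsection{Independence of the choices}

\begin{lemma}\label{lem:deep}
Any two deep functions carried by $(\lambda,D)$ satisfy $g\approx g'$.
\end{lemma}

\begin{proof}
The two classes differ by an integer combination of the classes $e$. Rounding the coefficients along the segment between them gives a sequence of positive integral classes with steps $\pm e$. So it suffices to compare positive classes $a$ and $a+e$. Let $\Delta$ be the disc whose boundary contains the edge dual to $e$.

In constructing a function $g$ of class $a$, we may place one zero of the adjacent sector just outside this edge, by inserting it in a slight extension of $\Delta$. Enlarge $\Delta$ by a shallow bump containing this zero and its saddle, so that $\arg g$ increases along the new rims. By Remark~\ref{rmk:widen}, widening the stack over the bump gives an equivalent book.

Now push the bump back by an isotopy supported near the wall, preserving the orbits outside the boxes and the levels inside them. This restores the stack and carries one strand of zeros across the wall. It takes $g$ to a carried function of class $a+e$.
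\end{proof}

Call two generic pairs $(\lambda,D)$ and $(\lambda',D')$ \emph{equivalent} if, for all large $k$ and every boundary function of degree $k$, their deep functions satisfy $g\approx g'$. By Lemma~\ref{lem:deep}, it suffices to check one deep function for each pair.

\begin{lemma}\label{lem:deform}
A generic pair is equivalent to all nearby pairs, with nearby boxes.
\end{lemma}

\begin{proof}
For the pairs in a small connected neighborhood of $(\lambda,D)$, genericity identifies the walls, and the positive cones all contain a fixed neighborhood of $[\lambda]$. For large $k$, one integral class near $k[\lambda]$ is therefore deep for all of them. It remains to see that its function is locally constant up to $\approx$.

The zero set of a carried function $g$ consists of finitely many orbit segments away from the walls. After a sufficiently small change of the pair, there is a diffeomorphism close to the identity that matches the boxes and their levels, and matches the flows near these segments. It takes $g$ to a function carried by the new pair, since the conditions on $g$ are open away from its zeros. The two books are then isotopic.
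\end{proof}

\begin{lemma}\label{lem:birth}
Let $D$ and $D\cup\Delta$ be cross-sections, where $\Delta$ is a disc in general position. Suppose that between any two visits to $\Delta$, an orbit meets $\inte D$. Then $(\lambda,D)$ and $(\lambda,D\cup\Delta)$ are equivalent.
\end{lemma}

\begin{proof}
We construct one function that is deep for both pairs and simple on $\Delta$. Such a function climbs the box of $\Delta$, so Lemma~\ref{lem:stack} adds the extra stack.

Enlarge the walls of $D$ to $W'$ by including the segments of $N^\circ$ through $\partial\Delta$. Let $\beta$ be a closed form near $W'$ that agrees with $\lambda$ on the walls, except that we use $d\theta$ near the side of $N$. Choose $g$ near $W'$ with $d\arg g=k\beta+\eta$, where $\eta$ is $C^1$-bounded independently of $k$. The walls cut $\Delta$ into cells. By hypothesis these lie in different prisms of $N^\circ\setminus W'$, so we may prescribe $g$ on them independently.

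In each cell, choose a point $q$ and extend $\beta$ as a closed form on the complement of $q$, equal to a positive multiple of the angular form near $q$. Generically its zeros on $\Delta$ are nondegenerate and miss $W'$. Near each center of $\beta$, choose an oriented coordinate with $\beta=\pm d|w|^2$, and put $\eta=d\arg w$. Extend $\eta$ as a closed form on the rest of the cell, angular near $q$, so that $k\beta+\eta$ is $d\arg g$ for an extension of $g$. This needs only a bounded adjustment of the periods, so $\eta$ remains $C^1$-bounded away from $q$ and the centers.

Near each center we now have $g=we^{\pm ik|w|^2}$, up to a constant, so the center has become a source. Near $q$ we have $g=w^n$, which we perturb to a generic polynomial. For large $k$, the remaining critical points of $\arg g$ are saddles near those of $\beta$. Since $\Delta$ is a disc, $g$ is simple on it. Extend $g$ over all the prisms as in Lemma~\ref{lem:class}. For both pairs its class is $k[\lambda]+O(1)$, which is deep.
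\end{proof}

\begin{proposition}\label{prop:path}
If $\lambda_0$ and $\lambda_1$ are joined by a path of contact forms as above, then any generic pairs $(\lambda_0,D_0)$ and $(\lambda_1,D_1)$ are equivalent.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:deform} and compactness of the path, it suffices to compare two cross-sections $D$ and $D'$ for one form. Use Lemma~\ref{lem:small} to choose a third cross-section $D''$, in general position and disjoint from both. Lemma~\ref{lem:deform} lets us thin the boxes of $D$ and $D'$ until they miss it.

If $C\supset D\cup D'$ and $\tau$ is small, an orbit meets $\inte D''$ between any two visits to one disc of $D$ or $D'$. If the discs of $D''$ are small, an orbit meets both $\inte D$ and $\inte D'$ between any two visits to one of them. Otherwise a limit would be a closed orbit missing $\inte D$ or $\inte D'$. Adding or removing one disc at a time by Lemma~\ref{lem:birth}, we pass through
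\[D,\qquad D\cup D'',\qquad D'',\qquad D'\cup D'',\qquad D'.\qedhere\]
\end{proof}

\section{Proof of the Giroux Correspondence}\label{sec:giroux}

It remains to see that a suitable cable is carried by a Reeb flow of the supported contact structure. We begin by putting the hypothesis in a convenient form.

\begin{lemma}\label{lem:collar}
Isotopic contact structures that agree near $\partial M$ are joined by a path of contact structures that is constant near $\partial M$.
\end{lemma}

\begin{proof}
By \cite{Gi91}, a surface whose characteristic foliation is divided by $\Gamma$ has a transverse contact vector field which is tangent to the contact planes exactly along $\Gamma$. The outward such fields form a convex set, and we choose them smoothly along the given path and equal at its ends. After straightening the resulting collars and rescaling, the path is $\ker(\beta_t+u\,ds)$ near $\partial M$. Here $\beta_t$ and $u$ are defined on $\partial M$, the function $u$ is independent of $t$, and $\beta_0=\beta_1$.

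The contact condition $u\,d\beta+\beta\wedge du>0$ is convex in $\beta$. So we may attach a long collar on which $\beta_t$ moves slowly and linearly to $\beta_0$, and then compress this collar into $M$. The new path is constant near $\partial M$. Its ends differ from the given structures only in that $ds$ is multiplied by a positive function of $s$, which we deform linearly to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $f_0$ and $f_1$ have the same boundary foliation and support the same contact structure. We may take $f_0=f_1$ on $\partial M$. Since the signs agree, the linear interpolation consists of books near $\partial M$. After an isotopy, therefore, $f_0=f_1$ near $\partial M$. All choices there will be the same for both books.

\smallskip\noindent\emph{Step 1: contact forms.}
Near $\Gamma$, choose oriented coordinates in which $M=\{x\le-z^2\}$, $\theta=y+z$, and $\pm z\ge0$ on $R_\pm$. Near $B_i$, use coordinates $(r,\theta,\varphi)$ with $\varphi$ locally constant on $\partial M$. Put
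\begin{align*}
X&=\partial_z, & \mu&=(1+x)\,dy &&\text{near }\Gamma,\\
X&=\partial_\varphi+\partial_\theta, & \mu&=r^2(d\theta-d\varphi) &&\text{near }B_i.
\end{align*}
The signs of the saddles allow us to extend $X$ near $\partial M$ so that $X\theta=1$ and $X$ points out along $\inte R_+$ and in along $\inte R_-$. Orient $R_\pm$ by $X$. Extend $\mu$ over these surfaces as a primitive of an area form, and then near $\partial M$ by pulling back along the flow.

By Lemma~\ref{lem:finger}(2), we obtain a form $\mu_i$ on $M$ with $d\mu_i>0$ on the pages. The kernel of $d\mu_i$ is spanned by an extension $X_i$ of $X$ with $X_i\theta_i=1$. Let $\sigma(r)$ rise from $0$ near $B_i$ to $1$ outside a thin tube. For small $c>0$,
\[\lambda_i=\sigma\,d\theta_i+(1-\sigma)\,d\varphi+c\mu_i\]
is an adapted contact form with Reeb direction $X_i$. For every $K\ge0$, the form $\lambda_i+K\rho\,d\theta_i$ is contact and positive on $\Gamma$, and its differential has sign $\pm$ on $\inte R_\pm\subset\partial M$. So $\ker\lambda_i$ is supported by $f_i$. By Lemma~\ref{lem:collar}, a path of contact forms that is constant near $\partial M$ joins $\lambda_0$ to $\lambda_1$.

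Within the region where the path is constant, remove the short orbits on which $x$ is nearly zero, and push the rest of the boundary slightly inward along $X$. The result is a manifold $N$ as in Section~\ref{sec:flow}.

\smallskip\noindent\emph{Step 2: cross-sections made of fingers.}
Take a small disc $\{\varphi=\text{const}\}$ across each component of $B_i$. Every other orbit that stays in $N$ passes through a small disc in a page that misses these. By compactness, finitely many such discs suffice, and we may put them in different pages. Join each to $B_i$ by a thin strip in its page, avoiding the first discs, which meet that page only in short slits. Tilt it slightly along the flow so that the pages cut it in arcs fanning out from $B_i$, and finish it with a tiny disc $\{\varphi=\text{const}\}$.

After a perturbation, this gives a generic family $D_i$ of disjoint fingers transverse to $X_i$. We thicken them by the flow of $X_i$. Now shrink $c$ and the support of $1-\sigma$ until $\lambda_i>0$ on the rims. This does not change $X_i$, and it makes $D_i$ a cross-section. Along the whole path, the periods on the side of $N$ are a common multiple of those of $d\theta$. After rescaling by constants, Proposition~\ref{prop:path} shows that $(\lambda_0,D_0)$ and $(\lambda_1,D_1)$ are equivalent.

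\smallskip\noindent\emph{Step 3: admissible functions.}
For large $n$, take the boundary function obtained from $f_0^n$ by subtracting a small multiple of $e^{in\varphi}$ near the binding. Choose a deep function $g_i$ carried by $(\lambda_i,D_i)$, with no zeros on $B_i$. It is admissible on $N^\circ$, because its zeros and $B_i$ are orbits, and both arguments increase along the flow.

We claim that it has an admissible filling. On each level of a box, $f_i$ is simple, so any path in the level is homotopic to one made of segments of leaves and counterclockwise arcs about points of $B_i$. We may therefore replace each strand of a filling by a homotopic strand along which $\theta_i$ increases, with as many turns about each arc of $B_i$ as we like. The homology class of the braid is unchanged, so by the proof of Lemma~\ref{lem:braid} the new braid is the zero set of another filling. With enough turns, a homotopy makes $\arg g_i$ increase along $B_i$. After a further small change, $g_i$ depends only on $\varphi$ in a tube $T_i$ about $B_i$.

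\smallskip\noindent\emph{Step 4: comparing the cables.}
Proposition~\ref{prop:cable} gives books $f_i'\sim f_i$ that agree outside $N$ and equal $P(f_i)g_i$ on $N$. Here $P$ has small radius and large degree $k$.

These books satisfy the hypotheses of Lemma~\ref{lem:stack} on every box. Their arguments increase along the rims. They climb in $T_i$, where the argument increases with $\varphi$. Outside $T_i$, take a vector field tangent to the zeros of $g_i$ along which both $z$ and $\theta_i$ increase. The derivative of $\arg g_i$ along it is bounded, so $f_i'$ climbs there for large $k$.

For simplicity on a generic level, note that $f_i'$ is a constant multiple of $P$ in $T_i$. Outside $T_i$, its foliation converges to that of $\theta_i$ away from the zeros of $g_i$ as $k\to\infty$. At each such zero, after magnification by $k$, it converges to the model $y+\arg(x+iy)$. So all its critical points are saddles. A sequence of cycles would either limit to a cycle for $\theta_i$ or shrink to a point and enclose an extremum, and neither is possible. Hence $f_i'\sim f_i'h_m$ for all $m$.

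Finally, we twist the strands of the pattern so that they follow the flow. Every component of $B_i$ meets a box, so there is a real function $\tau(\varphi)$, zero near $\partial N$, with $\tau'=1$ on $N^\circ$. Precompose $f_i'$ with rotation of $T_i$ through the angle $-\chi(r)\tau(\varphi)$, where $\chi$ is a cutoff equal to $1$ within the radius of $P$. This isotopy preserves the levels of the boxes. On $N^\circ$, the first factor of $f_i'$ is now invariant under $X_i$ where $\chi=1$, and elsewhere its argument has derivative $k(1-\chi)\ge0$.

Thus $f_i'$ is carried by $(\lambda_i,D_i)$, with a common boundary function of degree $k+n$. Its class is $k[d\theta_i]+[d\arg g_i]$. This class is deep, since $d\theta_i$ is positive on the flow and the rims and nonnegative on the boundary of each sector. By Step 2, for large $k$ and then large $m$,
\[f_0\sim f_0'\sim f_0'h_m\sim f_1'h_m\sim f_1'\sim f_1,\]
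where each $h_m$ is taken on the corresponding boxes. Lemma~\ref{lem:common} gives a common stabilization.

\smallskip
Conversely, consider a stabilization along $\gamma$. Lemma~\ref{lem:finger}(2), applied to the balls, gives adapted forms before and after stabilization that agree outside $N(\gamma)$ and near its boundary. By the same lemma, their restrictions to the ball extend to adapted forms for the disc book and the positive Hopf book of $S^3$, respectively. Both of these books support the standard tight structure. For large $K$ we therefore obtain supported contact structures that agree outside a ball with convex boundary and are tight inside it. Eliashberg \cite{El} proved that two tight contact structures on a ball which agree near the boundary are isotopic relative to the boundary. So stabilization preserves the supported contact structure.
\end{proof}

\end{document}
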